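\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
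\DeclareMathOperator{\IM}{Im}

\title[Gibbs measures for a fluid-structure problem]{Invariant Gibbs measures for a 2D fluid-structure interaction problem with free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a periodic, irrotational ideal fluid whose free surface carries an undamped elastic beam. At every temperature we construct the Gibbs measure of this system, without cutoff or renormalization. We prove that almost every initial state generates a unique global solution and that the resulting flow preserves the measure. Almost every solution is therefore recurrent, and its norm grows at most logarithmically. These solutions have infinite energy: the curvature and the normal velocity of the surface are as rough as white noise. The central step is a deterministic uniqueness theorem in a Besov--Orlicz space containing the typical states. It rests on sharp smoothing estimates for the Dirichlet-to-Neumann operator, a normal form with variable coefficients, and an Osgood argument. It also yields uniqueness and conservation of energy for finite-energy weak solutions, and their stability under small thermal noise.
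\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the problem}
Let $\T=\R/2\pi\mathbb Z$. An ideal fluid fills the domain $\Omega(t)=\{(x,y)\in\T\times\R:y<\eta(t,x)\}$, and its surface is an Euler--Bernoulli beam loaded by the pressure. The densities and the rigidity are normalized to one, and $g\ge0$ denotes gravity. The equations are
\[
\left\{\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla(P+gy)=0,\quad v=\nabla\Psi,\quad\Delta\Psi=0&&\text{in }\Omega(t),\\
&\partial_t\eta=v\cdot(-\eta_x,1),\qquad\partial_t^2\eta+\partial_x^4\eta=P&&\text{on }\partial\Omega(t),
\end{aligned}\right.
\]
with $v\to0$ as $y\to-\infty$. Following Zakharov \cite{Zak} and Craig--Sulem \cite{CS}, let $\psi=\Psi|_{y=\eta}$ and let $G(\eta)\psi=(\Psi_y-\eta_x\Psi_x)|_{y=\eta}$ be the Dirichlet-to-Neumann operator. In terms of the unknown $u=\psi+\partial_t\eta$ of Alazard, Shao and Yang \cite{ASY}, the problem becomes
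\begin{equation}\label{main}
\left\{\begin{aligned}
&\partial_t\eta=u-\psi,&&\psi=(1+G(\eta))^{-1}u,\\
&\partial_tu+\partial_x^4\eta+g\eta+\NN=0,&&\NN=\frac12\psi_x^2-\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}.
\end{aligned}\right.
\end{equation}
We take $\eta$ and $u$ of mean zero, which fixes the origin of $y$ and the additive constant in $\Psi$. We write $U=(\eta,u)$, and $\HH^s$ for the space of such pairs in $H^{s+2}\times H^s$. System \eqref{main} is Hamiltonian, with energy
\[
H(U)=\frac12\int u\,G(\eta)(1+G(\eta))^{-1}u\,dx+\frac12\int(\eta_{xx}^2+g\eta^2)\,dx,
\]
and the energy space is $\HH^0$.

Much of the theory of fluid-beam systems relies on viscosity or damping; see \cite{GH} and the recent papers \cite{Liu,WangYang}. Without dissipation, local results include \cite{AyKT} for a three-dimensional fluid and \cite{WanYang} for a massless nonlinear sheet. Alazard, Kukavica and Tuffaha \cite{AKT} constructed global weak solutions of \eqref{main} in $\HH^0$. On the real line, Alazard, Shao and Yang \cite{ASY} proved global well-posedness in $H^2\times L^2$ by reducing the system to a Schr\"odinger-type equation. Their uniqueness statement needs an auxiliary Strichartz norm, and they leave open whether finite-energy solutions conserve energy.

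These results lead to the question of what the system does for large times. On a periodic domain, waves can neither escape nor be damped. Statistical mechanics proposes, as the equilibrium of such a system, the Gibbs measure
\[
d\mu_\beta=Z_\beta^{-1}e^{-\beta H(U)}\,dU.
\]
For dispersive equations, the construction of this measure and the proof of its invariance go back to Lebowitz--Rose--Speer \cite{LRS} and Bourgain \cite{B94,B96}; see \cite{Oh,Deng,DNY} for some later developments. For the Euler equations in a fixed domain, see \cite{AC}. Probabilistic results on water waves, such as \cite{DIP,BGMS}, treat small smooth random data on finite time intervals. We know of no free boundary problem for the Euler equations for which a Gibbs measure has been shown to be invariant.

There is a simple obstruction. The quadratic energy of gravity waves makes $\eta$ a white noise, and with surface tension it makes $\eta$ a Brownian path. Neither bounds a Lipschitz domain. The bending energy gives $\eta\in C^{3/2-}$, so the fluid domain makes sense. The difficulty moves to the dynamics. Typical states lie just outside $\HH^{-1/2}$, which is where Sobolev norms stop controlling the slope. Moreover $\psi_x$ and $G(\eta)\psi$ are only distributions of regularity $-\frac12-$, so the individual products in $\NN$ are undefined. The purpose of this paper is to construct the Gibbs dynamics nevertheless.

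\subsection{Main result}
Let $D=-i\partial_x$ and set
\begin{equation}\label{defW}
\theta(n)=\frac{|n|}{1+|n|},\qquad\K(\eta)=(1+G(\eta))^{-1}-(1+|D|)^{-1},\qquad\W(U)=\frac12\int u\,\K(\eta)u\,dx.
\end{equation}
Then $H=H_0-\W$, where $H_0=\frac12\int(u\,\theta(D)u+\eta_{xx}^2+g\eta^2)\,dx$. Let $\mu^0_\beta$ be the Gaussian measure associated with $e^{-\beta H_0}$. Under $\mu_\beta^0$, the fields $\eta$ and $u$ are independent and centered, with covariances $\beta^{-1}(D^4+g)^{-1}$ and $\beta^{-1}\theta(D)^{-1}$.

With $\Delta_N$ the Littlewood--Paley blocks, define the spaces $\B_p$ and $\X$ by
\[
\|U\|_{\B_p}\simeq\sup_N\big(N^{3/2}\|\Delta_N\eta\|_{L^p}+N^{-1/2}\|\Delta_Nu\|_{L^p}\big),\qquad\|U\|_\X=\sup_{2\le p<\infty}p^{-1/2}\|U\|_{\B_p}.
\]
The space $\X$ corresponds to the Besov--Orlicz regularity of Brownian motion \cite{Cie}. We have $\HH^0\subset\X\subset\B_4\subset\HH^s$ for $s<-1/2$. Almost every $U$ for $\mu_\beta^0$ lies in $\X\setminus\HH^{-1/2}$.

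We show in Corollary \ref{ext} that $\W$, $\psi$ and $\NN$, first defined for trigonometric polynomials, extend uniquely to $\B_4$ if one requires continuity on bounded sets for the topology of distributions. No counterterm is needed. The extended $\psi$ is H\"older continuous, so its harmonic extension defines the fluid velocity in $\Omega$.

\begin{definition}\label{defsol}
A \emph{solution} on an interval $I$ is a map $U\in C(I;\HH^{-1})$ that is bounded in $\X$ on compact subintervals and satisfies \eqref{main} in the sense of distributions.
\end{definition}

\begin{theorem}\label{thmG}
Let $g\ge0$ and $\beta>0$.
\begin{enumerate}
\item The function $e^{\beta\W}$ is $\mu^0_\beta$-integrable. Hence $d\mu_\beta=Z_\beta^{-1}e^{\beta\W}d\mu^0_\beta$ is a probability measure equivalent to $\mu_\beta^0$.
\item There is a Borel set $\Sigma\subset\X$, independent of $\beta$, with $\mu_\beta(\Sigma)=1$, such that every $U_0\in\Sigma$ generates a unique solution $\Phi_tU_0$ on $\R$. The maps $\Phi_t$ form a group of Borel bijections of $\Sigma$.
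\item The measure $\mu_\beta$ is invariant under every $\Phi_t$.
\item For $\mu_\beta$-almost every $U_0$,
\[
\|\Phi_tU_0\|_\X\le C(U_0)\log^{3/4}(2+|t|)\qquad(t\in\R),
\]
and there are times $t_j\to\infty$ such that $\Phi_{t_j}U_0\to U_0$ in $\HH^s$ for all $s<-1/2$.
\item The Galerkin approximations \eqref{gal} converge to $\Phi_tU_0$ in $\mu_\beta$-probability in $C([-T,T];\HH^s)$, for all $T>0$ and $s<-1/2$.
\end{enumerate}
\end{theorem}

The uniqueness in (2) is deterministic. It requires no auxiliary space-time norm and no special structure of the solution.

\begin{theorem}\label{thmU}
Two solutions on an interval that agree at one time are equal.
\end{theorem}

These theorems also have consequences in the energy space.

\begin{corollary}\label{corE}
\begin{enumerate}
\item We have $\HH^0\subset\Sigma$. On $\HH^0$ the flow conserves $H$, and $(t,U_0)\mapsto\Phi_tU_0$ is continuous from $\R\times\HH^0$ to $\HH^0$. The weak solutions of \cite{AKT} are unique and are given by this flow.
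\item Let $U_*\in\HH^0$ and let $\mathsf G$ have law $\mu^0_1$. For each $\eps>0$, almost surely $U_*+\eps\mathsf G\in\Sigma$. As $\eps\to0$, $\Phi_t(U_*+\eps\mathsf G)\to\Phi_tU_*$ in probability in $C([-T,T];\HH^s)$, for all $T>0$ and $s<-1/2$.
\end{enumerate}
\end{corollary}

We do not prove that $\mu_\beta$ is ergodic, nor that every datum in $\X$ generates a solution.

\subsection{Relation to the nonlinear Schr\"odinger equation}
Set
\begin{equation}\label{omega}
\omega(n)=\big(\theta(n)(n^4+g)\big)^{1/2}=n^2-\tfrac12|n|+O(1),\qquad m(n)=\big(\omega(n)/\theta(n)\big)^{1/2}\simeq|n|.
\end{equation}
For the linearized system, $f=m(D)\eta+im(D)^{-1}u$ solves $\partial_tf+i\omega(D)f=0$. Under $\mu_\beta^0$ it has the regularity of a Brownian path, as in \cite{B94}. Here, however, the nonlinearity is nonlocal and nonpolynomial, and it loses half a derivative.

A simple count explains the proof. Suppose that a part of the Hamiltonian involves frequencies up to $N$ and has size $\eps_N$ on bounded sets of $\X$. It then drives the difference of two solutions at rate $N\eps_N$. The cubic part of $\W$ has size $N^{-1/2}$ and must be removed. The quartic part has size $N^{-1}$ up to logarithms, and is borderline. The proof has four steps.

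\begin{enumerate}
\item A Cauchy integral identity shows that $\K(\eta)$ gains $3/2$ derivatives, with no logarithmic loss, and with constants polynomial in the size of $\eta$. The estimate holds for slightly complex $\eta$. Bounds on the derivatives of $\W$ then follow from Cauchy's inequalities.
\item We split $\W$ into three pieces: a cubic term whose coefficient depends nonlinearly on the slope, an explicit term of size $N^{-1}\log N$, and a remainder of size $N^{-1}\sqrt{\log N}$. A normal form removes the first piece.
\item The $L^4$ Strichartz estimate handles the remainder, but it is not sufficient for the explicit term. For that term we use the $L^p$ bounds in $\X$ with $p\simeq\log\log N$. The resulting rate is $\log N\log\log N$, which still satisfies Osgood's condition.
\item Integrating out $u$ produces a determinant whose logarithm grows almost linearly with $\eta$. This gives the measure. Compactness and uniqueness then give the flow.
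\end{enumerate}

Several of these ideas have antecedents. Normal forms go back to Shatah \cite{Sh}. The cubic term resembles that of the good Boussinesq equation, for which see \cite{OS,Kish}. The variable exponent in step (3) comes from Yudovich \cite{Yud}, and an iteration with logarithmic rates was used with Gibbs measures by Bourgain \cite{B00}. The compactness method for invariant measures is due to \cite{AC,BTT}; see \cite{Rob} for a nonpolynomial equation. The Cameron--Martin theorem is used in Corollary \ref{corE} as in \cite{OQ}.

\subsection{Notations}
The letters $J,K,M,N$ denote dyadic integers $1,2,4,\dots$, and $n$ denotes a Fourier index. Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put $S_\lambda=\chi(D/\lambda)$ for $\lambda>0$, $\Delta_1=S_1$, and $\Delta_N=S_N-S_{N/2}$ for $N\ge2$. On functions of mean zero, $S_\lambda=0$ when $\lambda\le1/2$. The projections on $\pm n>0$ are $\PP_\pm$. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$ and $\|\cdot\|_{p\to q}$ for operator norms.

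Throughout, $A\ge1$ is a bound for the functions under consideration. The notation $a\lesssim b$ means $a\le CA^Cb$. Constants $C,c>0$ may depend on $g$ and on fixed orders of differentiation. They never depend on dyadic parameters or on a variable Lebesgue exponent.

\section{Analytic Preliminaries}

\subsection{Function spaces}
From now on we use the norms
\[
[U]_p=\|m(D)\eta\|_p+\|m(D)^{-1}u\|_p,\qquad\|U\|_{\B_p}=\sup_NN^{1/2}[\Delta_NU]_p.
\]
Smooth dyadic multipliers have integrable kernels, so this agrees with the previous definition up to constants independent of $p$. The norm $[\cdot]_2$ is equivalent to that of $\HH^{-1}$. Closed balls of $\X$ and of $\B_4$ are compact in $\HH^{-1}$. On them, convergence of each Fourier coefficient is equivalent to convergence in $\HH^s$, for any $s<-1/2$. By Bernstein's inequality, $\|\eta_x\|_\infty\le C\|U\|_{\B_3}$ and $\|\eta_x\|_{C^{1/4}}\le C\|U\|_{\B_4}$.

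The symplectic form is $\sigma(U,U')=\int(\eta u'-u\eta')\,dx$. For real $F$ and $1<p<\infty$, duality gives
\begin{equation}\label{dual}
[\Delta_JF]_{p'}\le C\sup\big\{|\sigma(\Delta_JV,F)|:[V]_p\le1\big\}.
\end{equation}
The Hamiltonian vector field of a real function $f$ is the mean-zero distribution $X_f$ defined by $\sigma(V,X_f(U))=Df(U)[V]$ for all real trigonometric polynomials $V$. The linear part of \eqref{main} is
\[
\A U=\big(\theta(D)u,\,-(D^4+g)\eta\big).
\]
It satisfies $\A^2=-\omega(D)^2$ and $\sigma(\A U,U')=-\sigma(U,\A U')$.

\subsection{Holomorphic functionals}
For $p\in\{3,4\}$ and a small absolute constant $\delta>0$, let
\[
\OO_A^p=\big\{U\text{ complex-valued}:\ \|\RE U\|_{\B_p}<A,\ \|\IM U\|_{\B_p}<\delta A^{-3}\big\}.
\]
The operators $S_\lambda$ are real and uniformly bounded. Replacing $U$ by a convex combination of functions $S_\lambda U$ therefore changes $A$ and $\delta$ only by absolute factors. We do this a bounded number of times, without further comment.

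We say that a series $f=\sum_Jf_J$ has \emph{order $\eps_J$ on $\B_p$} if, for every $A$, each $f_J$ is holomorphic on $\OO^p_A$, depends only on the Fourier coefficients with $|n|\le64J$, and satisfies $|f_J|\lesssim\eps_J$.

\begin{lemma}\label{cauchy}
Let $f$ have summable order $\eps_J$ on $\B_p$, and let $U$ be real with $\|U\|_{\B_p}\le A/2$. Then, with $M_+=\max M_i$,
\[
\big|D^kf(U)[\Delta_{M_1}V^1,\dots,\Delta_{M_k}V^k]\big|\lesssim\Big(\sum_{J\ge2^{-7}M_+}\eps_J\Big)\prod_{i=1}^kM_i^{1/2}[\Delta_{M_i}V^i]_p.
\]
\end{lemma}

\begin{proof}
The terms with $J<2^{-7}M_+$ do not contribute. For the others, apply Cauchy's inequality on a polydisc of radius $cA^{-3}$, and use $\|\Delta_MV\|_{\B_p}\le CM^{1/2}[\Delta_MV]_p$.
\end{proof}

\subsection{Strichartz estimate}
The following is a short-time form of Zygmund's $L^4$ estimate \cite{Zyg}. Put $e(q)=\frac3{2q}-\frac14$, so that $e(2)=\frac12$ and $e(4)=\frac18$.

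\begin{lemma}\label{stri}
Let $I$ be an interval of length $T\le1$, let $t_0\in I$, and let $q,q_1\in[2,4]$. If $\partial_tf+i\omega(D)f=F$, with $f$ of mean zero, then
\[
\|f\|_{L^\infty(I;L^2)}+T^{-e(q)}\|f\|_{L^q(I\times\T)}\le C\big(\|f(t_0)\|_2+T^{e(q_1)}\|F\|_{L^{q_1'}(I\times\T)}\big).
\]
\end{lemma}

\begin{proof}
First let $F=0$. We may assume that $f$ has only positive frequencies, the negative ones being treated in the same way. By \eqref{omega}, for $0<n<j$,
\[
\omega(n)+\omega(j-n)=2(n-j/2)^2+C_j+O(1).
\]
For fixed $j$, this value lies in a given interval of length $1/T$ for at most $CT^{-1/2}$ integers $n$. Exponential sums with frequencies in different such intervals are almost orthogonal in $L^2(I)$. Plancherel's theorem in $x$ and the Cauchy--Schwarz inequality give
\[
\|f^2\|^2_{L^2(I\times\T)}\le CT\cdot T^{-1/2}\|f(t_0)\|_2^4.
\]
This is the case $q=4$. H\"older's inequality between $L^2$ and $L^4$ gives $2\le q\le4$.

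For the Duhamel term, duality gives the $L^\infty L^2$ bound. It also gives the $L^4$ bound when the Duhamel integral is taken over all of $I$. The Christ--Kiselev lemma \cite{CK} states that restricting such an integral to earlier times preserves boundedness from $L^{a}_t$ to $L^b_t$ when $a<b$. Its constant is uniform here, since $q_1'\le2<4$. H\"older's inequality again gives the other values of $q$.
\end{proof}

\section{Low Regularity Dirichlet-to-Neumann Operator}\label{secDN}

In this section $\eta$ is a complex trigonometric polynomial of degree at most $2N$, with $(\eta,0)\in\OO_A^4$. In particular $\|\IM\eta_x\|_\infty\le1/2$. We put $z(x)=x+i\eta(x)$, so that $\frac12\le\RE z_x\le\frac32$. Summing dyadic blocks gives
\begin{equation}\label{zbounds}
\begin{gathered}
\|\partial^jz\|_\infty\lesssim N^{j-1}\quad(j\ge1),\qquad\|\partial^jz\|_4\lesssim N^{j-3/2}\quad(j\ge2),\\
\|z_x-z_x(\cdot-h)\|_4\lesssim|h|^{1/2}.
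\end{gathered}
\end{equation}

\subsection{Basics of the Dirichlet-to-Neumann operator}
After the change of variables $y\mapsto y-\eta(x)$, the function $(1+G(\eta))^{-1}u$ is the trace of the solution $\phi$ of
\[
\iint_{y<0}\big((\phi_x-\eta_x\phi_y)(\phi'_x-\eta_x\phi'_y)+\phi_y\phi'_y\big)\,dx\,dy+\int_{y=0}\phi\phi'\,dx=\int_{y=0}u\phi'\,dx\qquad\text{for all }\phi'.
\]
Here $\phi$ and $\phi'$ have square integrable gradients and traces of mean zero. For real $\eta$ this form is coercive, with constant $cA^{-2}$. The imaginary part of $\eta$ changes the coefficients by at most $C\delta A^{-2}$. By the Lax--Milgram theorem, $\K(\eta)$ thus extends holomorphically to complex $\eta$. It is symmetric for the bilinear pairing, and
\begin{equation}\label{LM}
\|\K(\eta)u\|_{H^{1/2}}\lesssim\|u\|_{H^{-1/2}}.
\end{equation}
We set $\K(\eta)1=0$.

For real $\eta$, put $\lambda_\eta=2(1+\|\eta_x\|_\infty)$. We recall the known trace inequality $G(\eta)\ge|D|/\lambda_\eta$ (see \cite{AKT}). Indeed, if $\phi$ is the flattened harmonic extension of $\psi$, then
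\[
\int\psi|D|\psi\,dx=\int_{-\infty}^0\partial_y\!\int\phi|D|\phi\,dx\,dy\le2\|\phi_x\|_{L^2}\|\phi_y\|_{L^2}\le\lambda_\eta\iint_\Omega|\nabla\Psi|^2.
\]
Since inversion reverses inequalities between positive operators,
\begin{equation}\label{lower}
\theta(D)-\K(\eta)=1-(1+G(\eta))^{-1}\ge\frac{|D|}{\lambda_\eta+|D|}.
\end{equation}

Introduce
\[
\gamma(\eta)=\frac1{1+i\eta_x},\qquad w=\psi_x-iG(\eta)\psi=(\partial_x+i)\psi-iu.
\]
For real data, a direct computation gives $\NN=\frac12\RE(\gamma w^2)$. Inserting $\psi=(1+|D|)^{-1}u+\K(\eta)u$, we find
\begin{equation}\label{wsplit}
w=w^0[u]+r[u],\qquad w^0[u]=-2i\theta(D)\PP_-u,\qquad r[u]=(\partial_x+i)\K(\eta)u.
\end{equation}
Note that $w^0$ has only negative frequencies.

For smooth real functions, Lannes' shape derivative formula \cite{Lan} (see also \cite{AKT}) gives $\frac{d}{d\tau}\big|_{\tau=0}\frac12\int\psi\,G(\eta+\tau\zeta)\psi\,dx=\int\zeta\NN\,dx$. Therefore
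\begin{equation}\label{shape}
\frac d{d\tau}\Big|_{\tau=0}\W(\eta+\tau\zeta,u)=-\frac12\RE\int\zeta\gamma w^2\,dx.
\end{equation}
Thus $X_\W=(-\K(\eta)u,-\NN)$, and \eqref{main} reads
\begin{equation}\label{ham}
\partial_tU=\A U+X_\W(U).
\end{equation}

\subsection{The Cauchy integral}
Define
\[
\mathcal C_\eta f(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int\cot\frac{z(x)-z(y)}2\,f(y)\,dy,\qquad\LL_\eta f(x)=\frac1\pi\int\ell(x,y)f(y)\,dy,
\]
where
\[
\ell(x,y)=\log\frac{\sin\frac{z(x)-z(y)}2}{\sin\frac{x-y}2}.
\]
The branch is chosen by deforming $\eta$ to $0$. Then $\ell$ is smooth and symmetric on $\T^2$, and holomorphic in $\eta$. The operator $\mathcal C_0$ is the Hilbert transform, with symbol $-i\operatorname{sgn}n$. Differentiating the kernel gives
\begin{equation}\label{Lid}
\partial_x\LL_\eta=z_x\mathcal C_\eta-\mathcal C_0,\qquad\frac d{d\tau}\Big|_{\tau=0}\LL_{\eta+\tau\zeta}=i[\zeta,\mathcal C_\eta].
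\end{equation}

\begin{lemma}\label{lemL}
For $(p,q)\in\{(4,2),(2,4/3)\}$ and every integer $k\ge0$,
\begin{equation}\label{Lest}
\|\Delta_J\LL_\eta\|_{p\to q}+\|\LL_\eta\Delta_J\|_{p\to q}\lesssim J^{-3/2}\min(1,N/J)^k.
\end{equation}
\end{lemma}

\begin{proof}
The two pairs of exponents are dual to each other and $\ell$ is symmetric. It therefore suffices to estimate $\Delta_J\LL_\eta$. Write $h=x-y$, with $|h|\le\pi$. Since $z_x\in C^{1/4}$,
\[
\frac1{z(x)-z(y)}=\frac1{z_x(x)h}+O(|h|^{-3/4}).
\]
The truncated Hilbert transforms are uniformly bounded on $L^{4/3}$, $L^2$ and $L^4$. The same then holds for $\mathcal C_\eta$, and for the operators with kernels $(z(x)-z(y))^{-1}\mathbf 1_{|h|>\eps}$. By \eqref{Lid},
\begin{equation}\label{Llip}
\|\LL_\eta-\LL_{\eta'}\|_{p\to q}\lesssim\|\eta-\eta'\|_4.
\end{equation}

We claim that
\begin{equation}\label{Lder}
\|\partial_x^k\LL_\eta\|_{p\to q}\lesssim N^{k-3/2}\qquad(k\ge2).
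\end{equation}
Since $1/q=1/p+1/4$, an operator with kernel $a(x,y)$ has norm at most $\int\|a(\cdot,\cdot-h)\|_4\,dh$. Write
\[
\ell=\log Z+\varphi(z(x)-z(y))-\varphi(h),\qquad Z=\int_0^1z_x(y+th)\,dt,\qquad\varphi(\zeta)=\log\frac{\sin(\zeta/2)}{\zeta/2}.
\]
The derivatives of $\varphi$ are bounded on $|\RE\zeta|\le3\pi/2$. By \eqref{zbounds}, the terms containing $\varphi$ satisfy \eqref{Lder}. It remains to treat $\log Z$, and we recall that $\RE Z\ge1/2$.

Suppose $|h|\le1/N$. For $j\ge1$, the function $\partial_x^jZ$ is $O(N^j)$ in $L^\infty$. At fixed $h$, it is $O(N^{j-1/2})$ in $L^4$. Hence $\partial_x^k\log Z$ is $O(N^{k-1/2})$ in $L^4$, and integration in $h$ gives $N^{k-3/2}$.

Suppose $|h|>1/N$. Then $\partial_x^k\log Z$ is a linear combination of three kinds of terms.
\begin{itemize}
\item The term $\partial^kz(x)/(z(x)-z(y))$. This is a truncated singular integral followed by multiplication by $\partial^kz$, so its norm is $\lesssim N^{k-3/2}$.
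\item The terms $\prod_{i=1}^j\partial^{k_i}z(x)/(z(x)-z(y))^j$, with $2\le j<k$, $k_i\ge1$ and $\sum k_i=k$. Some $k_i$ is at least $2$, so their $L^4$ norm is $\lesssim N^{k-j-1/2}|h|^{-j}$.
\item The term $h^{-k}\big((z_x(x)/Z)^k-1\big)$, whose $L^4$ norm is $\lesssim|h|^{1/2-k}$.
\end{itemize}
The last two bounds integrate to $N^{k-3/2}$ over $|h|>1/N$. This proves \eqref{Lder}.

For $J>N$, \eqref{Lest} follows from \eqref{Lder}. For $2\le J\le N$, write $\LL_\eta=\LL_{S_J\eta}+(\LL_\eta-\LL_{S_J\eta})$. Apply \eqref{Lder} with $k=2$ and $N=J$ to the first term, and \eqref{Llip} to the second. For $J=1$, use \eqref{Llip} and $\LL_0=0$.
\end{proof}

\subsection{A sharp smoothing estimate}

\begin{proposition}\label{propK}
Estimate \eqref{Lest} holds with $\K(\eta)$ in place of $\LL_\eta$.
\end{proposition}

\begin{proof}
First let $\eta$ and $u$ be real and smooth. The function $F'=\Psi_x-i\Psi_y$ is holomorphic and periodic in $\Omega$, and it decays exponentially at depth. Moreover $w=F'(z)z_x$. The Plemelj formula gives $z_x\mathcal C_\eta w=iw$. By \eqref{Lid} and \eqref{wsplit},
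\[
\partial_x\LL_\eta w=2i\PP_+w=-2(1+|D|)\PP_+\K(\eta)u.
\]
Combining this with its complex conjugate, we obtain
\begin{equation}\label{Kid}
\K(\eta)u=-\frac i2\theta(D)\big(\PP_+\LL_\eta w-\PP_-\LL_{-\eta}w^*\big),
\end{equation}
where $w^*=2i\theta(D)\PP_+u+(\partial_x-i)\K(\eta)u$. Both sides are linear in $u$ and holomorphic in $\eta$, so \eqref{Kid} holds for complex data as well.

By Lemma \ref{lemL} and Bernstein's inequality,
\[
\|\Delta_J\LL_{\pm\eta}\Delta_M\|_{2\to2}\lesssim\max(J,M)^{-3/2}\min(J,M)^{1/4}.
\]
For $\frac12\le s\le\frac{11}{10}$, the right-hand side multiplied by $J^{s+1/5}M^{1-s}$ is at most $\max(J,M)^{-1/20}$. Hence $\LL_{\pm\eta}$ maps $H^{s-1}$ to $H^{s+1/5}$ for these $s$.

Start from \eqref{LM} and use \eqref{Kid} three times. This gives $\|\K(\eta)u\|_{H^{11/10}}\lesssim\|u\|_2$. If $u\in L^4$, then $\LL_\eta w^0[u]\in H^{13/10}$ by Lemma \ref{lemL}, and likewise for the conjugate term. One more application of \eqref{Kid} gives $\|\K(\eta)u\|_{H^{13/10}}\lesssim\|u\|_4$. Since $H^{3/10}\subset L^4$, we conclude that
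\[
\|w\|_p+\|w^*\|_p\lesssim\|u\|_p\qquad(p=2,4).
\]
Inserting this into \eqref{Kid} and using Lemma \ref{lemL} gives the bound for $\Delta_J\K(\eta)$. The bound for $\K(\eta)\Delta_J$ follows by symmetry.
\end{proof}

\begin{corollary}\label{corr}
Suppose $\|\Delta_Mu\|_4\lesssim M^{1/2}$ for all $M$. Then, for every $k\ge0$,
\[
\|\partial_x^kr[u]\|_2\lesssim N^k\sqrt{\log2N},\qquad\|r[\Delta_Mu]\|_2\lesssim(N/M)^k\quad(M\ge N).
\]
\end{corollary}

\begin{proof}
With $M_+=\max(J,M)$, Proposition \ref{propK} gives, for every $k$,
\[
\|\Delta_Jr[\Delta_Mu]\|_2\lesssim JM_+^{-3/2}\min(1,N/M_+)^kM^{1/2}.
\]
Summing in $J$ proves the second estimate. Summing in $M$ gives $\|\Delta_Jr[u]\|_2\lesssim\min(1,N/J)^k$. The first estimate follows by orthogonality.
\end{proof}

\section{Paralinearization of the Hamiltonian}

\subsection{The main terms}
For $U=(\eta,u)$ and $w^0=w^0[u]$, set
\begin{gather*}
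\eta_N=\Delta_N\eta,\qquad w_K=\Delta_Kw^0,\qquad W_N=(S_{16N}-S_{N/32})w^0,\\
\gamma_K=\gamma(S_K\eta),\qquad\kappa_K=S_{2^{-14}K}\gamma_K,\qquad\rho_K=(\gamma_K-\kappa_K)w_K+(\gamma_K-\gamma_{K/2})S_{K/2}w^0.
\end{gather*}
Since $\gamma_KS_Kw^0-\gamma_{K/2}S_{K/2}w^0=\kappa_Kw_K+\rho_K$, we have
\begin{equation}\label{abel}
\gamma_MS_Mw^0=\sum_{K\le M}(\kappa_Kw_K+\rho_K).
\end{equation}
We have $|\gamma_K|\le2$. Also, for every $p$,
\[
\|\gamma_K-\kappa_K\|_p\le CK^{-1}\|\partial_x\gamma_K\|_p\le CK^{-1/2}\|U\|_{\B_p},\qquad\|\gamma_K-\gamma_{K/2}\|_p\le CK^{-1/2}\|U\|_{\B_p}.
\]
Therefore $\|\rho_K\|_p\le C\|U\|_{\B_{2p}}^2$. In particular,
\begin{equation}\label{rho}
\|\rho_K\|_2\lesssim1\quad\text{on }\OO_A^4,\qquad\|\rho_K\|_p\le Cp\|U\|_\X^2\quad\text{for real }U\text{ and }p\ge2.
\end{equation}

Let $\alpha_{N,K}=-1$ for $K\le N/32$, and $\alpha_{N,K}=-1/2$ otherwise. Define
\[
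\M_N=\sum_{K\le16N}\alpha_{N,K}\int\eta_NW_Nw_K\kappa_K\,dx,\qquad R_N=\sum_{K\le16N}\alpha_{N,K}\rho_K,
\]
and
\[
\M=\sum_N\M_N,\qquad\RR=\sum_N\int\eta_NW_NR_N\,dx.
\]
Since $\|\eta_NW_N\|_2\lesssim N^{-1}$, the series $\M$ and $\RR$ have orders $N^{-1/2}$ and $N^{-1}\log2N$ on $\B_4$.

\begin{proposition}\label{propW}
There is a series $\E$ of order $J^{-1}\sqrt{\log2J}$ on $\B_4$ such that
\[
\W=\RE(\M+\RR+\E)
\]
on real trigonometric polynomials.
\end{proposition}

\begin{proof}
Let $\eta^{N,\tau}=S_{N/2}\eta+\tau\eta_N$ for $0\le\tau\le1$. Since $\W(0,u)=0$, formula \eqref{shape} gives
\[
\W=-\frac12\RE\sum_N\int_0^1I_{N,\tau}(u,u)\,d\tau,\qquad I_{N,\tau}(a,b)=\int\eta_N\,\gamma\,w[a]\,w[b]\,dx.
\]
Here $\gamma$ and $w[\cdot]=w^0[\cdot]+r[\cdot]$ are those of the surface $\eta^{N,\tau}$, which has degree at most $2N$. All these expressions are holomorphic on $\OO_A^4$, and we estimate them there, uniformly in $\tau$. With $\phi=\eta_N\gamma$, \eqref{zbounds} gives
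\[
\|\partial^k\phi\|_4\lesssim N^{k-3/2}\ \ (k\ge0),\qquad\|\phi\|_\infty\lesssim N^{-5/4},\qquad\|\partial^k\gamma\|_4\lesssim N^{k-1/2}\ \ (k\ge1).
\]

\emph{Step 1: high frequencies of $u$.} Write
\[
I_{N,\tau}(u,u)=I_{N,\tau}(S_{16N}u,S_{16N}u)+\sum_{M\ge32N}I_{N,\tau}(a,b),
\]
where $a=\Delta_Mu$ and $b=(S_M+S_{M/2})u$. The functions $w^0[a]$ and $w^0[b]$ are $O(M^{1/2})$ in $L^4$. By Corollary \ref{corr},
\begin{align*}
\Big|\int\phi\,r[a]\,w^0[b]\Big|&\lesssim N^{-3/2}(N/M)^3M^{1/2},\\
\Big|\int\phi\,r[a]\,r[b]\Big|&\lesssim N^{-5/4}(N/M)^3\sqrt{\log2N},\\
\Big|\int\phi\,w^0[a]\,r[b]\Big|&\lesssim M^{1/2-3}\|\partial^3(\phi\,r[b])\|_{4/3}\lesssim N^{-3/2}(N/M)^3M^{1/2}\sqrt{\log2N}.
\end{align*}
For the last term, both $w^0[a]$ and $w^0[b]$ have negative frequencies. Their product therefore has spectrum in $n<-M/2$, and we may replace $\gamma$ by $(1-S_{M/8})\gamma$. Thus
\[
\Big|\int\eta_N\gamma\,w^0[a]\,w^0[b]\Big|\lesssim N^{-3/2}\cdot M^{-3}N^{5/2}\cdot M.
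\]
Each of the four bounds is $\lesssim NM^{-2}\sqrt{\log2M}$. For fixed $M$, the sum over $N\le M/32$ is $\lesssim M^{-1}\sqrt{\log2M}$, and it depends only on frequencies $|n|\le2M$. We put it in $\E$.

\emph{Step 2: removal of $r$.} In $I_{N,\tau}(S_{16N}u,S_{16N}u)$, Corollary \ref{corr} bounds the terms containing $r$ by
\[
N^{-3/2}N^{1/2}\sqrt{\log2N}+N^{-5/4}\log2N\lesssim N^{-1}\sqrt{\log2N}.
\]
They go into $\E$. What remains is $\int\eta_N\gamma(S_{16N}w^0)^2dx$.

\emph{Step 3: the coefficient.} We have
\[
(S_{16N}w^0)^2=W_N(S_{16N}w^0+S_{N/32}w^0)+(S_{N/32}w^0)^2.
\]
The function $\eta_N(S_{N/32}w^0)^2$ has spectrum in $|n|>3N/8$. So only $(1-S_{N/8})\gamma$ contributes to its integral against $\gamma$, and that integral is $\lesssim N^{-3/2}N^{-1/2}N=N^{-1}$.

Let $M\in\{16N,N/32\}$, with $M\ge1$ (otherwise $S_Mw^0=0$). Then $\|\gamma-\gamma_M\|_4\lesssim N^{-1/2}$. Replacing $\gamma S_Mw^0$ by $\gamma_MS_Mw^0$ thus produces another error $\lesssim N^{-1}$. The remaining expression does not depend on $\tau$. By \eqref{abel}, after multiplication by $-\frac12$ it equals $\M_N+\int\eta_NW_NR_N\,dx$.
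\end{proof}

\begin{corollary}\label{ext}
The function $\W$ and the distribution $X_\W=(-\K(\eta)u,-\NN)$ have unique extensions to real $U\in\B_4$ that are continuous on bounded sets for the topology of $\HH^{-1}$. For $\|U\|_{\B_4}\le A/2$ we have $|\W(U)|\lesssim1$ and
\begin{equation}\label{XW}
[\Delta_JX_\W(U)]_{4/3}\lesssim1,\qquad[\Delta_JDX_\W(U)\Delta_MV]_{4/3}\lesssim\min(J,M)^{1/2}[\Delta_MV]_4.
\end{equation}
\end{corollary}

\begin{proof}
By Proposition \ref{propW}, $\W$ is the real part of a series of order $J^{-1/2}$. This series converges uniformly on bounded sets, and so does its derivative in a fixed direction. Each term is a continuous function of finitely many Fourier coefficients. This gives the extensions. They are unique because $S_JU\to U$ in $\HH^{-1}$, boundedly in $\B_4$. The estimates follow from Lemma \ref{cauchy} and \eqref{dual}.
\end{proof}

By \eqref{XW} and Bernstein's inequality, $\psi=(1+|D|)^{-1}u+\K(\eta)u$ belongs to $C^{1/4}$.

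On $\HH^0$ the extensions agree with the definitions of \cite{AKT}, where $\psi$ is the variational solution and $\NN=\partial_x\int_{-\infty}^\eta\Psi_x\Psi_y\,dy$. Indeed, those expressions are continuous from $W^{1,\infty}\times H^{-1/2}$ to distributions, by the variational formulation. They also coincide with ours on trigonometric polynomials.

\subsection{Normal form}

\begin{proposition}\label{propNF}
There are $N_*=N_*(g)$ and a series $\sum_{N\ge N_*}\Y_N$ of order $N^{-2}$ on $\B_3$ such that
\[
\sum_{N\ge N_*}\big(\M_N(U)-D\Y_N(U)[\A U]\big)
\]
has order $N^{-1}$ on $\B_4$.
\end{proposition}

\begin{proof}
Let $U^\pm=\frac12(U\mp i\omega(D)^{-1}\A U)$. Then $U=U^++U^-$ and $(\A U)^\pm=\pm i\omega(D)U^\pm$. In the variables $(m(D)\eta,m(D)^{-1}u)$, the maps $U\mapsto U^\pm$ are constant matrices, so they are bounded on $\B_p$. Denote by $\eta_N^\pm$, $W_N^\pm$, $w_K^\pm$ the linear expressions $\eta_N$, $W_N$, $w_K$ evaluated at $U^\pm$. Define
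\[
\Y_N=2\pi\sum_{K\le16N}\alpha_{N,K}\sum_{e\in\{\pm\}^3}\ \sum_{n_0+n_1+n_2+n_3=0}\frac{\widehat{\kappa_K}(n_0)\,\widehat{\eta_N^{e_1}}(n_1)\,\widehat{W_N^{e_2}}(n_2)\,\widehat{w_K^{e_3}}(n_3)}{i\,\Xi_e},
\]
where $\Xi_e=e_1\omega(n_1)+e_2\omega(n_2)+e_3\omega(n_3)$.

\emph{Step 1: the divisor.} Put $a=-n_2$ and $b=-n_3$, so that $n_1=a+b-n_0$. We regard $(a,b,n_0)$ as real variables in the box
\[
a\in[N/64,64N],\qquad b\in[K/4,4K],\qquad|n_0|\le2^{-12}K.
\]
This box contains the support of the sum, with a fixed margin. Let $a_+=\max(a,b)$ and $a_-=\min(a,b)$. Since $K\le16N$, we have $|n_0|\le a_-/4$. Hence $\frac34a_-\le n_1-a_+\le\frac54a_-$, and
\[
n_1^2-a^2-b^2\ge\tfrac32a_+a_--\tfrac7{16}a_-^2\ge ab.
\]
For $\xi\ge1/4$ we have $\omega(\xi)=\xi^2+O(\xi)$, $\omega'(\xi)=2\xi+O(1)$ and $\omega^{(j)}(\xi)=O(\xi^{2-j})$. Apply the second of these to $\omega(n_1)-\omega(a_+)$, and the first to $\omega(a_-)$. We get
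\[
\omega(n_1)-\omega(a)-\omega(b)\ge ab-Ca_-\ge\tfrac12ab\qquad(N\ge N_*).
\]
So $|\Xi_e|\ge cNK$ for every $e$, and $|\Xi_e|\ge cN^2$ if $e_1=e_2$. When $e_1=-e_2$, we use
\[
\omega(n_1)-\omega(a)=(b-n_0)\int_0^1\omega'\big(a+t(b-n_0)\big)\,dt.
\]
In both cases we obtain $|\partial_a^i\partial_b^j\partial_{n_0}^l\Xi_e|\le C|\Xi_e|N^{-i}K^{-j-l}$.

It follows that $NK/\Xi_e$, multiplied by a cutoff adapted to the box, is the Fourier transform of a function bounded in $L^1(\R^3)$. The inner sum in $\Y_N$ is therefore $(NK)^{-1}$ times an average of integrals of products of translates of the four factors. In particular, it obeys H\"older's inequality with constant $C(NK)^{-1}$.

\emph{Step 2: the estimates.} Put $\kappa_K$ in $L^\infty$ and the other factors in $L^3$. On $\OO^3_A$,
\[
|\Y_N|\lesssim\sum_K(NK)^{-1}N^{-3/2}N^{1/2}K^{1/2}\lesssim N^{-2}.
\]
Now differentiate $\Y_N$ in the direction $\A U$. The derivatives of the three linear factors produce the factor $i\Xi_e$, and so they add up to $\M_N$. The remaining term is the same sum with $\kappa_K$ replaced by
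\[
D\kappa_K[\A U]=-iS_{2^{-14}K}\big(\gamma_K^2\,\partial_xS_K\theta(D)u\big).
\]
On $\OO_A^4$ this function is $O(K^{3/2})$ in $L^4$. Putting all four factors in $L^4$, we bound the remaining term by
\[
\sum_{K\le16N}(NK)^{-1}K^{3/2}N^{-1}K^{1/2}\lesssim N^{-1}.\qedhere
\]
\end{proof}

\section{Uniqueness}

In this section we prove Theorem \ref{thmU}. Let $U^0,U^1$ be two solutions on a compact interval. Choose $A$ so that their norms in $\X$, $\B_3$ and $\B_4$ are at most $A/2$. Put
\[
V=U^1-U^0,\qquad V_M=\Delta_MV,\qquad U^\tau=U^0+\tau V\quad(0\le\tau\le1).
\]
The functions $U^\tau$ satisfy the same bounds, and $[V_M]_4\lesssim M^{-1/2}$.

\subsection{The transformed equation}
Let $N_0\ge N_*$ be a parameter. Set
\[
\Y=\RE\sum_{N\ge N_0}\Y_N,\qquad\mathcal Z(U)=\W(U)-\RE\sum_{N\ge N_0}D\Y_N(U)[\A U].
\]
By Propositions \ref{propW} and \ref{propNF}, we have $\mathcal Z=\RE(\RR+\E')$. Here $\E'$ has order $J^{-1}\sqrt{\log2J}$ on $\B_4$, with constants depending on $N_0$.

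\begin{lemma}\label{lemT}
If $U$ is a solution, then $\widetilde U=U-X_\Y(U)$ satisfies
\[
\partial_t\widetilde U=\A\widetilde U+X_{\mathcal Z}(U)-DX_\Y(U)X_\W(U).
\]
\end{lemma}

\begin{proof}
By Corollary \ref{ext}, each Fourier coefficient of $U$ is $C^1$ in time. Let $f=\RE\Y_N$, which is a smooth function of finitely many coefficients, and let $f_1(U)=Df(U)[\A U]$. Then
\[
Df_1(U)[V']=D^2f(U)[\A U,V']+Df(U)[\A V'].
\]
Since $\A$ is antisymmetric for $\sigma$, this says that $X_{f_1}=DX_f\A U-\A X_f$. By \eqref{ham},
\[
\partial_tX_f(U)=\A X_f(U)+X_{f_1}(U)+DX_f(U)X_\W(U).
\]
We sum this identity over $N\ge N_0$. By \eqref{XW} and Bernstein's inequality,
\begin{equation}\label{XW3}
\|\Delta_KX_\W(U)\|_{\B_3}\lesssim K^{1/2+5/12}=K^{11/12}.
\end{equation}
Test against a fixed trigonometric polynomial. The terms $X_f$, $X_{f_1}$ and $DX_fX_\W$ are then $O(N^{-2})$, $O(N^{-1/2})$ and $O(N^{-2+11/12})$ respectively. All the series thus converge uniformly in time.
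\end{proof}

Let $\widetilde V=\widetilde U^1-\widetilde U^0$.

\begin{lemma}\label{lemD}
With a constant independent of $N_0$,
\begin{equation}\label{near}
[\Delta_J(\widetilde V-V)]_4\lesssim\max(J,N_0)^{-5/12}[V]_2.
\end{equation}
Moreover, $\partial_t\widetilde V-\A\widetilde V=F^1+F^2$, where, with constants depending on $N_0$,
\begin{align}
[\Delta_JF^1]_{4/3}&\lesssim\sum_Me_{J,M}[V_M]_4,\qquad e_{J,M}=\sqrt{\log2M}\Big(\frac{\min(J,M)}{\max(J,M)}\Big)^{1/4}+J^{-1/12},\label{F1}\\
[\Delta_JF^2]_{q'}&\lesssim p\log(2J)\sum_{M\sim J}[V_M]_q,\qquad\frac2q+\frac1p=1,\quad2\le p<\infty.\label{F2}
\end{align}
Here $M\sim J$ means that $M/J$ lies between two absolute constants.
\end{lemma}

\begin{proof}
We write each difference as the integral over $\tau$ of the derivative at $U^\tau$ in the direction $V=\sum V_M$. The bounds below, together with $[V_M]_4\lesssim M^{-1/2}$, show that the resulting series converge absolutely. In view of \eqref{dual}, we test against $V'_J=\Delta_JV'$. Let $M_+=\max(J,M)$ and $M_-=\min(J,M)$.

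\emph{The change of unknown.} By Lemma \ref{cauchy},
\[
|D^2\Y[V_M,V'_J]|\lesssim\max(M_+,N_0)^{-2}(JM)^{1/2}[V_M]_3[V'_J]_3.
\]
Use Bernstein's inequality from $L^2$ to $L^3$ on the input, and from $L^{3/2}$ to $L^4$ on the output. The left-hand side of \eqref{near} is then bounded by
\[
\sum_M\max(M_+,N_0)^{-2}M^{2/3}J^{11/12}[V]_2,
\]
which proves \eqref{near}.

\emph{The remainder $\E'$.} By Lemma \ref{cauchy},
\[
|D^2\E'[V_M,V'_J]|\lesssim\sqrt{\log2M_+}\,(M_-/M_+)^{1/2}[V_M]_4[V'_J]_4\lesssim e_{J,M}[V_M]_4[V'_J]_4.
\]

\emph{The term $\RR$.} Let $F^2$ be the contribution in which both derivatives fall on $\eta_NW_N$:
\[
\sigma(V',F^2)=\RE\sum_N\int_0^1\!\!\int R_N(U^\tau)\big(\eta_N[V]\,W_N[V']+\eta_N[V']\,W_N[V]\big)\,dx\,d\tau.
\]
By \eqref{rho}, $\|R_N(U^\tau)\|_p\lesssim p\log2N$. For $V'=V'_J$, only $N\sim J$ contributes. H\"older's inequality gives \eqref{F2}.

In the other terms, at least one derivative falls on some $\rho_K$. The map $U\mapsto\rho_K\in L^2$ is bounded and holomorphic on $\OO_A^4$, and it depends only on frequencies $|n|\le2K$. The map $U\mapsto\eta_NW_N\in L^2$ is $O(N^{-1})$, and it depends only on frequencies comparable to $N$. If exactly one derivative falls on $\rho_K$, then $N\sim M_+$ and $cM_-\le K\le16N$. If both do, then $cM_+\le K\le16N$. By Cauchy's inequalities, the sum of these terms is
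\[
\lesssim M_+^{-1}\log(2M_+/M_-)\,(JM)^{1/2}[V_M]_4[V'_J]_4\lesssim e_{J,M}[V_M]_4[V'_J]_4.
\]

\emph{The term $DX_\Y X_\W$.} Its derivative, tested against $V'_J$, is
\[
D^3\Y[X_\W,V_M,V'_J]+D^2\Y[DX_\W V_M,V'_J].
\]
By Lemma \ref{cauchy} and \eqref{XW3}, the first term is bounded by $[V_M]_4[V'_J]_4$ times
\[
\sum_KK^{11/12}\max(K,M_+)^{-2}(JM)^{1/2}\lesssim J^{-1/12}.
\]
By \eqref{XW} and Bernstein's inequality, $\|\Delta_KDX_\W V_M\|_{\B_3}\lesssim K^{17/12}[V_M]_4$. So the second term is bounded by $[V_M]_4[V'_J]_4$ times
\[
\sum_KK^{17/12}\max(K,J)^{-2}J^{1/2}\lesssim J^{-1/12}.
\]
Collecting in $F^1$ all terms other than $F^2$ proves \eqref{F1}.
\end{proof}

\subsection{The Osgood argument}

\begin{proof}[Proof of Theorem \ref{thmU}]
Let $I$ be an interval of length $T\le1$, with $t_0\in I$. Set
\[
a_M=\sup_I[V_M]_2+T^{-1/8}\Big(\int_I[V_M]_4^4\,dt\Big)^{1/4},\qquad\|a\|^2=\sum_Ma_M^2,
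\]
and define $\tilde a_M$ in the same way from $\widetilde V$. We have $a_M\lesssim M^{-1/2}$. By \eqref{near},
\[
\|a\|\le\|\tilde a\|+C(A)N_0^{-1/3}\|a\|.
\]
Fix $N_0$ so large that $\|a\|\le2\|\tilde a\|$. We also have $[\widetilde V]_2\lesssim[V]_2$. From now on, constants may depend on $A$ and $N_0$.

By H\"older's inequality, $(\int_I[V_M]_q^q\,dt)^{1/q}\le CT^{e(q)}a_M$ for $2\le q\le4$. Apply Lemma \ref{stri} to the complex unknown associated with $\Delta_J\widetilde V$. We take $q_1=4$ for $F^1$, and $q_1=q$ as in \eqref{F2} for $F^2$. Note that $2e(4)+\frac12=\frac34$ and $2e(q)+\frac1p=1-\frac1{2p}$. We obtain
\begin{equation}\label{block}
\tilde a_J\le C[\Delta_J\widetilde V(t_0)]_2+CT^{3/4}\sum_Me_{J,M}a_M+CT^{1-\frac1{2p}}\,p\log(2J)\sum_{M\sim J}a_M.
\end{equation}

Let $k\ge2$ be an integer, and put $\delta_k=2^{-2^k/3}$. We split the sums at $M=2^{2^k}$. Below this frequency there are $2^k+1$ dyadic values, and we use Young's and the Cauchy--Schwarz inequalities. Above it we use $a_M\le CM^{-1/2}$. This gives
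\[
\Big\|\sum_Me_{J,M}a_M\Big\|_{\ell^2_J}\le C(2^{k/2}\|a\|+\delta_k),\qquad\big\|\log(2M)a_M\big\|_{\ell^2_M}\le C(2^k\|a\|+\delta_k).
\]
Choose $p=k$ and $T\le\eps k^{-1}2^{-k}$, with $0<\eps\le1$. Since $(k2^k)^{1/(2k)}\le2$,
\[
T^{3/4}2^{k/2}\le\eps^{3/4},\qquad T^{1-\frac1{2k}}\,k2^k\le2\eps^{3/4}.
\]
So \eqref{block} yields
\[
\|a\|\le C\big([V(t_0)]_2+\delta_k\big)+C\eps^{3/4}\|a\|.
\]
Fix $\eps$ small, independently of $k$, and let $y(t)=[V(t)]_2$. There is $C_1$, independent of $k$, such that
\[
y(t)+\delta_k\le C_1\big(y(t_0)+\delta_k\big)\qquad\text{for }|t-t_0|\le\eps k^{-1}2^{-k}.
\]
For $k$ large, we may iterate this $\lfloor c2^k\rfloor$ times with $2C_1^{c2^k}\le\delta_k^{-1/2}$. Since $\delta_k^{1/2}=\delta_{k-1}$, there are $k_0$ and $c_1>0$ such that, for $k\ge k_0$,
\[
y(t_0)\le\delta_k\quad\Longrightarrow\quad y(t)\le\delta_{k-1}\quad\text{for }|t-t_0|\le c_1/k.
\]

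Suppose now that $y(t_0)=0$. Apply this implication successively with the indices $k',k'-1,\dots,k$. We get $y(t)\le\delta_{k-1}$ for $|t-t_0|\le c_1\sum_{j=k}^{k'}1/j$. The harmonic series diverges, so $y\le\delta_{k-1}$ on the whole interval. Letting $k\to\infty$ gives $V=0$.
\end{proof}

\section{The Gibbs Measure}

Fix $\beta_0>0$. In this section and the next, $\beta\ge\beta_0$. Constants may depend on $\beta_0$, but not on $\beta$. We omit $\beta$ from the notation for the measures.

Let $\Pi_d$ be the projection on the frequencies $1\le|n|\le d$, and let $\mu^0_d$ be the image of $\mu^0$ under $\Pi_d$. Set
\[
d\mu_d=Z_d^{-1}e^{\beta\W}d\mu_d^0,\qquad Z_d=\int e^{\beta\W}d\mu_d^0,\qquad\xi_N(U)=N^{1/2}\sup_{p\ge2}p^{-1/2}[\Delta_NU]_p.
\]
Thus $\|U\|_\X=\sup_N\xi_N(U)$.

\subsection{Gaussian estimates}

\begin{lemma}\label{gauss}
Let $f$ be a real centered Gaussian trigonometric polynomial of degree at most $2N$. Suppose its covariance operator on $L^2$ is at most $s^2N^{-2}$. Then $\xi(f)=N^{1/2}\sup_{p\ge2}p^{-1/2}\|f\|_p$ satisfies
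\[
\operatorname{Prob}(\xi(f)>R)\le(2N)^{-cR^2/s^2}\qquad(R\ge Cs).
\]
\end{lemma}

\begin{proof}
We may take $s=1$. The variance of $f(x)$ is at most $C/N$, so $\mathbb E\int e^{cNf^2}dx\le C$. For any real function $h$ and $p\ge2$ we have $\|h\|_p\le\sqrt p\int e^{h^2}dx$. Hence $\mathbb E\,\xi(f)\le C$.

Next, $pN^{2/p}\ge c\log2N$. By Bernstein's inequality, $\xi(h)\le CN(\log2N)^{-1/2}\|h\|_2$ for $h$ of degree at most $2N$. Thus $\xi(f)$ is a function of a standard Gaussian vector, with Lipschitz constant $L\le C(\log2N)^{-1/2}$. The Gaussian concentration inequality $\operatorname{Prob}(\xi>\mathbb E\xi+t)\le e^{-t^2/(2L^2)}$ (see \cite{Bog}) concludes the proof.
\end{proof}

Under $\mu^0$, both $m(D)\eta$ and $m(D)^{-1}u$ have covariance $(\beta\omega(D))^{-1}$. So for $R\ge R_0$, uniformly in $d$,
\begin{equation}\label{tail0}
\mu_d^0(\xi_N>R)\le(2N)^{-c\beta R^2},\qquad\mu^0_d(\|U\|_\X>R)\le e^{-c\beta R^2}.
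\end{equation}
The same bounds hold for $\mu^0$.

\subsection{The determinant}
For fixed $\eta$, the density of $\mu_d$ is Gaussian in $u$. Integrating $e^{\beta\W}$ in $u$ against $\mu_d^0$ gives
\[
D_d(\eta)=\det(1-\mathcal S)^{-1/2},\qquad\mathcal S=\Pi_d\,\theta(D)^{-1/2}\K(\eta)\,\theta(D)^{-1/2}\Pi_d.
\]

\begin{proposition}\label{det}
With $A=1+\|(\eta,0)\|_{\B_4}$, we have $D_d(\eta)\le\exp(CA\log2A)$, uniformly in $d$.
\end{proposition}

\begin{proof}
Let $s_1\ge s_2\ge\cdots$ be the eigenvalues of $\mathcal S$. We give two bounds for them.

By \eqref{lower}, $1-\mathcal S\ge(1+|D|)/(\lambda_\eta+|D|)$. The min-max principle gives, with $j'=\lceil j/2\rceil$,
\[
-\log(1-s_j)\le\log\frac{\lambda_\eta+j'}{1+j'}\le\frac{2\lambda_\eta}j\le\frac{CA}j.
\]

By Proposition \ref{propK} and Bernstein's inequality, $\|(1-S_J)\K(\eta)\|_{2\to2}\le CA^CJ^{-5/4}$. Since $S_J\K(\eta)$ has rank at most $4J$, we get $s_j\le CA^Cj^{-5/4}$.

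Choose $j_0\le(2A)^{C'}$ so large that the second bound gives $\sum_{j>j_0}\max(s_j,0)\le1/2$. Using the first bound for $j\le j_0$, we find
\[
-\sum_j\log(1-s_j)\le CA\log(2j_0)+1\le CA\log2A.\qedhere
\]
\end{proof}

\subsection{Construction of the measure}

\begin{proposition}\label{propM}
We have $\frac12e^{-C\beta}\le Z_d\le C$. For $R\ge R_0$, uniformly in $d$,
\begin{equation}\label{tail}
\mu_d(\xi_N>R)\le(2N)^{-c\beta R^{4/3}}.
\end{equation}
Moreover, $e^{\beta\W(\Pi_dU)}\to e^{\beta\W(U)}$ in $L^1(\mu^0)$.
\end{proposition}

\begin{proof}
By Proposition \ref{det} and \eqref{tail0}, $\|D_d\|_{L^2(\mu_d^0)}\le C$. In particular $Z_d\le C$. Some fixed ball of $\X$ has $\mu_d^0$-measure at least $1/2$, and $\W$ is bounded on it. This gives the lower bound for $Z_d$.

By the Cauchy--Schwarz inequality, any event $E$ that depends only on $\eta$ satisfies
\[
\mu_d(E)\le Ce^{C\beta}\mu_d^0(E)^{1/2}.
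\]
We apply this to the events $\{\xi_N(\eta,0)>R/2\}$ and $\{\lambda_\eta>NR^{2/3}\}$. By \eqref{tail0}, their $\mu^0_d$-measures are at most $(2N)^{-c\beta R^2}$ and $e^{-c\beta N^2R^{4/3}}$.

Conditionally on $\eta$, the field $u$ is centered Gaussian. By \eqref{lower}, its covariance is at most $\beta^{-1}(1+\lambda_\eta|D|^{-1})$. If $\lambda_\eta\le NR^{2/3}$, then Lemma \ref{gauss} applies to $m(D)^{-1}\Delta_Nu$ with $s^2=C\beta^{-1}R^{2/3}$. It bounds the conditional probability of $\{\xi_N(0,u)>R/2\}$ by $(2N)^{-c\beta R^{4/3}}$. Adding the three bounds and enlarging $R_0$ to absorb $Ce^{C\beta}$ proves \eqref{tail}.

For $U\in\X$, the sequence $\Pi_dU$ is bounded in $\B_4$, by M.~Riesz's theorem, and it converges to $U$ in $\HH^{-1}$. By Corollary \ref{ext}, $\W(\Pi_dU)\to\W(U)$ almost surely. On the set $\{\|\Pi_dU\|_\X\le R\}$, the functions $e^{\beta\W(\Pi_dU)}$ are bounded uniformly in $d$. By \eqref{tail}, their integrals over the complement are at most $Ce^{-c\beta R^{4/3}}$. They are therefore uniformly integrable, and Vitali's theorem concludes the proof.
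\end{proof}

This proves part (1) of Theorem \ref{thmG}, with $Z_\beta\le C$. It also shows that the measures
\[
d\hat\mu_d=Z_d^{-1}e^{\beta\W(\Pi_dU)}d\mu^0
\]
converge to $\mu=\mu_\beta$ in total variation. The image of $\hat\mu_d$ under $\Pi_d$ is $\mu_d$.

\section{Cauchy Problem}

\subsection{Galerkin approximations}
On the range of $\Pi_d$, consider
\begin{equation}\label{gal}
\partial_tU=\A U+\Pi_dX_\W(U),\qquad U(0)=\Pi_dU_0.
\end{equation}
This is the Hamiltonian system of the restriction of $H$. Thus $H$ is conserved. It controls $\|\eta\|_{H^2}$, hence $\lambda_\eta$, and then $\|u\|_2$ by \eqref{lower}. The flow $\Phi^d_t$ is therefore global. By Liouville's theorem, it preserves $\mu_d$. Set
\[
\mathfrak m_d(U_0)=\sup_{|t|\le T}\|\Phi^d_t\Pi_dU_0\|_\X.
\]

\begin{lemma}\label{supt}
For $R\ge R_0$, we have $\hat\mu_d(\mathfrak m_d>R)\le C(1+T)e^{-c\beta R^{4/3}}$, uniformly in $d$.
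\end{lemma}

\begin{proof}
The projections $\Pi_d$ are uniformly bounded on $L^{4/3}$. By \eqref{XW} and Bernstein's inequality, a solution of \eqref{gal} satisfies
\[
\xi_N(\partial_tU)\le CN^{5/2}(1+\|U\|_\X)^C.
\]
Since $\xi_N$ is a seminorm,
\[
\sup_{|t|\le T}\big(\xi_N(U(t))-R\big)_+\le\big(\xi_N(U(0))-R\big)_++\int_{-T}^T\mathbf 1_{\xi_N(U(t))>R}\,\xi_N(\partial_tU)\,dt.
\]
Take expectations, and use the invariance of $\mu_d$ and the Cauchy--Schwarz inequality. By \eqref{tail}, all moments of $\|U\|_\X$ are bounded uniformly in $d$. We get
\[
\mu_d\Big(\sup_{|t|\le T}\xi_N(U(t))>R+1\Big)\le C(1+T)N^{5/2}(2N)^{-c\beta R^{4/3}/2}.
\]
Summing over $N$ gives the result, after enlarging $R_0$.
\end{proof}

\begin{lemma}\label{compact}
Let $U^j$ be a sequence of solutions of \eqref{main} on $[-T,T]$, or of solutions of \eqref{gal} with $d=d_j\to\infty$. Assume that $\sup_t\|U^j(t)\|_\X\le R$ and that $U^j(0)\to U_0$ in $\HH^{-1}$. Then $U_0$ generates a solution $U$ on $[-T,T]$ with $\sup_t\|U(t)\|_\X\le R$. Moreover, $U^j\to U$ in $C([-T,T];\HH^s)$ for all $s<-1/2$.
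\end{lemma}

\begin{proof}
By \eqref{XW}, each Fourier coefficient of $U^j$ is Lipschitz in time, uniformly in $j$. The ball of radius $R$ in $\X$ is compact in $\HH^s$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence that converges in $C([-T,T];\HH^s)$. By Corollary \ref{ext}, the limit is a solution with datum $U_0$. Theorem \ref{thmU} shows that all these limits coincide.
\end{proof}

\subsection{Global flow and invariance}

\begin{proof}[Proof of Theorem \ref{thmG}, (2)--(5)]
Let $\Sigma_{T,R}$ be the set of data that generate a solution on $[-T,T]$ bounded by $R$ in $\X$. By Lemma \ref{compact}, this set is compact in $\HH^{-1}$, and the solution map is continuous on it. Put
\[
\Sigma=\bigcap_{T\in\mathbb N}\bigcup_{R\in\mathbb N}\Sigma_{T,R}.
\]
By Theorem \ref{thmU}, $\Sigma$ is exactly the set of data that generate a global solution. It is Borel and invariant, and the maps $\Phi_t$ form a group of Borel bijections of it.

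Lemma \ref{supt} and the convergence of $\hat\mu_d$ in total variation give
\begin{equation}\label{limsup}
\limsup_{d\to\infty}\mu(\mathfrak m_d>R)\le C(1+T)e^{-c\beta R^{4/3}}.
\end{equation}
If $\mathfrak m_d(U_0)\le R$ for infinitely many $d$, then $U_0\in\Sigma_{T,R}$ by Lemma \ref{compact}. By Fatou's lemma,
\begin{equation}\label{sigma}
\mu(\Sigma_{T,R}^c)\le C(1+T)e^{-c\beta R^{4/3}}\qquad(R\ge R_0).
\end{equation}
Hence $\mu(\Sigma)=1$, which proves (2).

Fix $s<-1/2$. For $U_0\in\Sigma$, let
\[
\eps_d(U_0)=\sup_{|t|\le T}\|\Phi_t^d\Pi_dU_0-\Phi_tU_0\|_{\HH^s}.
\]
By Lemma \ref{compact}, $\mathbf 1_{\mathfrak m_d\le R}\,\eps_d\to0$ pointwise, for each $R$. Together with \eqref{limsup}, this shows that $\eps_d\to0$ in probability. This is (5).

Let $f$ be bounded and Lipschitz on $\HH^{-1}$. The invariance of $\mu_d$ reads
\[
\int f(\Phi^d_t\Pi_dU_0)\,d\hat\mu_d=\int f(\Pi_dU_0)\,d\hat\mu_d.
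\]
Using (5) and the convergence in total variation, we obtain $\int f\circ\Phi_t\,d\mu=\int f\,d\mu$. This is (3).

For (4), apply \eqref{sigma} with $T=2^j$ and $R=C'j^{3/4}$, where $C'$ is large. The Borel--Cantelli lemma gives the logarithmic bound. Finally, $\Phi_1$ preserves a Borel probability measure on the separable metrizable space $\bigcap_{s<-1/2}\HH^s$. By Poincar\'e's recurrence theorem, almost every point is recurrent.
\end{proof}

\subsection{Finite-energy solutions}

\begin{proof}[Proof of Corollary \ref{corE}]
(1) Let $U_0\in\HH^0$. The Galerkin solutions are bounded in $\HH^0\subset\X$, uniformly in $t$ and $d$. So $U_0\in\Sigma$ by Lemma \ref{compact}.

The function $H_0^{1/2}$ is an equivalent Hilbert norm on $\HH^0$. By Corollary \ref{ext}, $\W$ is weakly continuous on bounded subsets of $\HH^0$. Hence
\[
H(\Phi_tU_0)\le\lim_dH(\Pi_dU_0)=H(U_0).
\]
Applying this to the datum $\Phi_tU_0$ and the time $-t$ gives equality.

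Suppose that $t_j\to t$ and $U_0^j\to U_0$ in $\HH^0$. By Lemma \ref{compact}, $\Phi_{t_j}U_0^j\to\Phi_tU_0$ weakly in $\HH^0$. Since $H_0=H+\W$, the norms converge as well, so the convergence is strong.

Finally, a weak solution in the sense of \cite{AKT} has $(\eta,\psi)\in L^\infty(H^2\times H^1)$, and is continuous in time with values in slightly larger spaces. After subtracting the means, $(\eta,\psi+G(\eta)\psi)$ is a solution in the sense of Definition \ref{defsol}, by the remarks following Corollary \ref{ext}. Theorem \ref{thmU} applies. The means are determined by the initial data.

(2) Let $\beta=\eps^{-2}$, and let $\nu_\beta$ be the law of $U_*+\eps\mathsf G$. By the Cameron--Martin theorem \cite{Bog}, $\nu_\beta$ is equivalent to $\mu_\beta^0$, and its density has norm $e^{\beta H_0(U_*)}$ in $L^2(\mu^0_\beta)$. In particular $\nu_\beta(\Sigma)=1$.

Let $B=\{\|U\|_\X\le\|U_*\|_\X+1\}$. Then $\nu_\beta(B)\to1$ as $\eps\to0$. For $\beta\ge1$, we have $d\mu^0_\beta\le Ce^{C\beta}d\mu_\beta$ on $B$. The Cauchy--Schwarz inequality and \eqref{sigma} give
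\[
\nu_\beta(B\setminus\Sigma_{T,R})\le C(1+T)^{1/2}e^{C\beta-c\beta R^{4/3}},
\]
with $C$ depending on $U_*$. Fix $R$ so large that the right-hand side tends to zero as $\beta\to\infty$, and that $U_*\in\Sigma_{T,R}$. Then $U_*+\eps\mathsf G$ belongs to $\Sigma_{T,R}$ with probability tending to one. It also converges to $U_*$ in $\HH^{-1}$. The solution map is continuous on $\Sigma_{T,R}$, which completes the proof.
\end{proof}

\end{document}
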